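\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\tr{\triangle}
\newcommand{\ov}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{On the Abrikosov Problem in the Lowest Landau Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the ratio $\av{|u|^4}/\av{|u|^2}^2$ over the periodic states of the lowest Landau level, with any number of vortices per cell. In the plane, Abrikosov's conjecture predicts the value $1.159595\dots$ given by the triangular lattice. We show that this ratio obeys the linear programming bound for the Gaussian energy of point configurations. This solves the problem in $\C^4$ and $\C^{12}$, and derives the planar conjecture from one case of the Cohn--Kumar conjecture, which is not proved here. With no hypothesis, we obtain the planar lower bound $1.159590$, and we identify the minimizers on hexagonal tori carrying as many as $81$ vortices.
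\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Abrikosov problem}

The states of the lowest Landau level on $\C^d$ are the functions
$$
u(z)=e^{-\frac\pi2|z|^2}f(z),\qquad f \mbox{ entire},\quad f\neq0 .
$$
The square integrable ones, together with $0$, form the Bargmann--Fock space $\E$. A state is \emph{periodic} if $|u|$ is invariant under some lattice $\Gamma\subset\C^d$. Writing $\av{\,\cdot\,}$ for the mean over a cell, we then set
$$
\beta(u)=\frac{\av{|u|^4}}{\av{|u|^2}^2},\qquad \beta_d=\inf\big\{\beta(u)\;:\;u \mbox{ periodic state on }\C^d\big\}.
$$
The infimum runs over all lattices. When $d=1$, the area of a cell equals the number of zeros (vortices) of $u$ in it, and this number is arbitrary.

Let
$$
\gamma(k)=e^{-\pi|k|^2},\qquad \omega(k,z)=\mathfrak{Im}(k\cdot\ov z),\qquad \Gamma^\circ=\{k\;:\;\omega(k,\Gamma)\subset\Z\}.
$$
A lattice $\Lambda$ is \emph{symplectic} if $\Lambda^\circ=\Lambda$. Riemann's theta function then gives a $\Lambda$-periodic state $\theta_\Lambda$ \cite[\S3]{Mu}, and
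\begin{equation}\label{lattice}
\beta(\theta_\Lambda)=\sum_{\lambda\in\Lambda}\gamma(\lambda).
\end{equation}
For the triangular lattice $\Lambda_\tr\subset\C$ of covolume one, we write $\theta_\tr$ and $\beta_\tr=1.1595952\dots$. \emph{Abrikosov's conjecture} is the identity
\begin{equation}\label{A}\tag{A}
\beta_1=\beta_\tr .
\end{equation}

\subsection{Origin of the problem} The constant $\beta_1$ appears in two physical settings.

\subsubsection{Superconductivity} Abrikosov \cite{Ab} found that the energy of a type II superconductor near its second critical field is governed by $\beta(u)$. Kleiner, Roth and Autler \cite{KRA} then observed that the triangular lattice does better than the square one. Rigorous derivations from the Ginzburg--Landau functional are given in \cite{AS,FK}. They lead to the minimization of $\beta$ on large tori, and leave the value of the minimum undetermined.

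\subsubsection{Rotating Bose--Einstein condensates} The same constant multiplies the interaction in the Thomas--Fermi description of a fast rotating condensate \cite{ABN,NR}. Aftalion, Blanc and Nier \cite{ABN} bound the ground state energy from above with the factor $\beta_\tr$, and from below with the factor $1$.

\medskip

With one vortex per cell, the optimality of $\Lambda_\tr$ follows from \eqref{lattice} and a theorem of Montgomery \cite{Mo}; see also \cite{NV}. The linear stability of $\theta_\tr$ is studied in \cite{GST}. For general states, the Cauchy--Schwarz inequality gives $\beta_1\geq1$, and Hedenmalm's work on zero packing \cite{He} concerns the strictness of bounds of this kind. We know of no earlier lower bound which is appreciably larger than~$1$.

\subsection{Comparison with similar problems}

For points interacting by pairs, optimality of a lattice can be proved by the linear programming method of Cohn, Elkies and Kumar \cite{CE,CK}. Write $\widehat g(\xi)=\int g(x)e^{-2\pi ix\cdot\xi}dx$ on $\R^{2d}$, and $\Lambda^*$ for the Euclidean dual of $\Lambda$. The method is sharp for the potential $\gamma$ if $\Lambda$ has the following property.
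\begin{equation}\label{CKp}\tag{CK}
\begin{array}{l}
\mbox{There is a real radial Schwartz function $g$ with $g\leq\gamma$ and $\widehat g\geq0$ on $\R^{2d}$,}\\
\mbox{such that $g=\gamma$ on $\Lambda\setminus\{0\}$ and $\widehat g=0$ on $\Lambda^*\setminus\{0\}$.}
\end{array}
\end{equation}
This is a case of \cite[Conjecture 9.4]{CK} for $\Lambda_\tr$, $E_8$ and the Leech lattice. For the last two, Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV} construct such a function for every Gaussian. For $\Lambda_\tr$, we recall that a computer-assisted construction was announced in 2026 \cite{OAI}. We quote this announcement from memory and have not checked it, so we keep \eqref{CKp} as an explicit hypothesis in the plane.

Petrache and Serfaty \cite{PS} showed that the Cohn--Kumar conjecture implies the optimality of $\Lambda_\tr$ for the Coulomb energy, which describes well separated vortices. Their argument does not apply to \eqref{A}, because $\beta(u)$ is not a sum of pair interactions between the zeros of~$u$.

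Closer to our setting is the work of G\'erard, Germain and Thomann \cite{GGT}. They obtain the sharp \emph{upper} bound for $\|u\|_{L^4}^4$ on $\E$ by expanding a product of two states in an orthogonal family, which turns the energy into a sum of squares; magnetic translations play a central role in their variational analysis. We expand the product of $u$ with a magnetic translate of $u$, in two different ways. This produces infinitely many representations of the same energy as a weighted sum of squares, and a good choice of weight gives a sharp \emph{lower} bound.

The resulting duality identity (Proposition \ref{dual}) is not new. It is the self-transform property of the radar ambiguity function \cite{Si}, and the self-duality of the structure factor in the quantum Hall effect \cite{Ha}. A related identity is combined with linear programming on hyperbolic surfaces in \cite{KMP}. To our knowledge, it has not been used for \eqref{A}.

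\subsection{Main results}

\subsubsection{A general lower bound} We call \emph{certificate} a radial Schwartz function $H$ on $\C^d$ such that
$$
H\geq0,\qquad H+\widehat H=2\gamma .
$$

\begin{thm}\label{thmLP}
Let $H$ be a certificate.

$(i)$ Every periodic state satisfies $\beta(u)\geq H(0)$.

$(ii)$ For every $0<b<H(0)$, there is a radial Schwartz probability density $\chi$ such that
$$
\int|u|^4\geq b\int\big(\chi*|u|^2\big)^2\qquad\mbox{for all }u\in\E .
$$
\end{thm}

\begin{thm}\label{thmsharp}
If a symplectic lattice $\Lambda\subset\C^d$ satisfies \eqref{CKp}, then $\beta_d=\beta(\theta_\Lambda)$. In particular:

$(i)$ The theta functions of $E_8$ and of the Leech lattice are minimizers, and
$$
\beta_4=E_4(i)=1.455\dots,\qquad \beta_{12}=\tfrac7{12}E_4(i)^3=1.799\dots,
$$
where $E_4$ is the Eisenstein series of weight $4$.

$(ii)$ Property \eqref{CKp} for $\Lambda_\tr$ implies Abrikosov's conjecture \eqref{A}.
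\end{thm}

\subsubsection{The planar constant} On its own, this paper thus stops short of \eqref{A}. Without \eqref{CKp}, we determine $\beta_1$ to five decimal places.

\begin{thm}\label{thmplane}
There holds $1.159590<\beta_1\leq\beta_\tr<1.159596$.
\end{thm}

\subsubsection{Classification of minimizers} On tori of moderate size, the remaining error can be removed, again with no hypothesis. The magnetic translations $R_\alpha$ are defined in \eqref{defR}.

\begin{thm}\label{thmtori}
Let $m\in\{1,2,3,4,5,6,8,9\}$, and let $u$ be an $m\Lambda_\tr$-periodic state. Then $\beta(u)\geq\beta_\tr$. Equality holds if and only if $u=cR_\alpha\theta_\tr$ for some $c\neq0$ and $\alpha\in\C$.
\end{thm}

For arbitrary tori, we characterize $\theta_\tr$ by the lengths of its frequencies. Set $n(k)=\frac{\sqrt3}2|k|^2$, so that $n$ takes the values $a^2+ab+b^2$, $a,b\in\Z$, on $\Lambda_\tr$.

\begin{thm}\label{thmrigid}
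Let $u$ be a periodic state on $\C$, and assume that $n(k)\in\Z$ for every frequency $k$ of $|u|^2$. Then $u=cR_\alpha\theta_\tr$, up to a rotation of the plane.
\end{thm}

By \eqref{master} below, this gives all the minimizers on all tori as soon as one has a certificate with $H(0)=\beta_\tr$ whose zeros satisfy $n(k)\in\Z$.

\subsubsection{Fast rotating condensates} For $G>0$ and $h>0$, let
$$
e_h=\inf\Big\{\int_\C|w|^2|v|^2+\frac G2|v|^4\;:\;v=e^{-\frac{|w|^2}{2h}}f(w),\ f\mbox{ entire},\ \int_\C|v|^2=1\Big\}.
$$

\begin{thm}\label{thmBEC}
There holds
$$
\frac23\sqrt{\frac{2\times1.15959\,G}\pi}\leq\liminf_{h\to0}e_h\leq\limsup_{h\to0}e_h\leq\frac23\sqrt{\frac{2\beta_\tr G}\pi}.
$$
If $\Lambda_\tr$ satisfies \eqref{CKp}, then $e_h$ converges to the right-hand side.
\end{thm}

The upper bound is due to \cite{ABN}. The relative gap between the two bounds drops from about $7\%$ to less than $3\cdot10^{-6}$.

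\subsection{Organization of the paper} Section~\ref{S2} establishes the duality identity. Theorems~\ref{thmLP}, \ref{thmsharp} and~\ref{thmplane} are derived from it in Section~\ref{S3}. Section~\ref{S4} contains the two classification results, and Section~\ref{S5} treats the trapped problem. The polynomial used in the planar case is described in the appendix.

\section{Symmetries, ambiguity function and duality}\label{S2}

\subsection{Magnetic translations} For $\alpha\in\C^d$, let
\begin{equation}\label{defR}
R_\alpha u(z)=e^{i\pi\omega(\alpha,z)}u(z+\alpha)=f(z+\alpha)\,e^{-\pi z\cdot\ov\alpha-\frac\pi2|\alpha|^2}e^{-\frac\pi2|z|^2}.
\end{equation}
These operators map states to states, and
\begin{equation}\label{comm}
R_\alpha R_{\alpha'}=e^{i\pi\omega(\alpha',\alpha)}R_{\alpha+\alpha'}=e^{2\pi i\omega(\alpha',\alpha)}R_{\alpha'}R_\alpha .
\end{equation}
Let $u$ be $\Gamma$-periodic and $\lambda\in\Gamma$. The meromorphic function $R_\lambda u/u$ has modulus one, so it is a constant $c_\lambda$, called the multiplier of $u$. By \eqref{comm}, the multipliers of $R_\alpha u$ are $e^{2\pi i\omega(\alpha,\lambda)}c_\lambda$. This has two consequences.
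\begin{itemize}
\item For every $\alpha\in\C^d$, the function
$$
\rho_\alpha(z)=R_\alpha u(z)\,\ov{u(z)}\,e^{-2\pi i\omega(\alpha,z)}
$$
is $\Gamma$-periodic. Note that $\rho_0=|u|^2$.
\item For $k\in\Gamma^\circ$, the operator $R_k$ acts on the space of states with multipliers $(c_\lambda)$. It is unitary for the scalar product $\av{v\ov w}$.
\end{itemize}

\subsection{The ambiguity function} We treat two settings at once.
\begin{itemize}
\item If $u$ is $\Gamma$-periodic, $\av{\,\cdot\,}$ is the mean over a cell, and $dk$ is the counting measure on $\Gamma^\circ$.
\item If $u\in\E$, $\av{\,\cdot\,}$ is the integral over $\C^d$, and $dk$ is the Lebesgue measure on $\C^d$. Recall that $\E\subset L^\infty$.
\end{itemize}
In both cases, Parseval's identity reads $\av{|\rho|^2}=\int|\av{\rho\,e^{2\pi i\omega(k,\cdot)}}|^2dk$. We define
$$
A(k)=\av{R_ku\,\ov u},\qquad\mbox{so that}\quad |A(k)|\leq A(0)=\av{|u|^2}.
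$$

\begin{lem}\label{coef}
For every $\alpha\in\C^d$ and every $k$,
$$
\big|\av{\rho_\alpha\,e^{2\pi i\omega(k,\cdot)}}\big|^2=\gamma(k-\alpha)\,|A(k)|^2 .
$$
\end{lem}

\begin{proof}
If $u\in\E$, we may assume by density that $f$ is a polynomial. Since $2i\omega(k,z)=k\cdot\ov z-\ov k\cdot z$, formula \eqref{defR} gives
$$
J(z,\alpha):=e^{\frac\pi2|\alpha|^2-\pi\alpha\cdot\ov k}\rho_\alpha(z)e^{2\pi i\omega(k,z)}
=f(z+\alpha)\ov{f(z)}\,e^{-\pi(z+\alpha)\cdot(\ov z+\ov k)+\pi k\cdot\ov z}.
$$
The right-hand side is holomorphic in $\alpha$, and $\partial_{\alpha_j}J=\partial_{z_j}J$. As a function of $z$, it is periodic or rapidly decreasing, so $\av{\partial_{z_j}J}=0$. Hence $\av{J(\cdot,\alpha)}$ does not depend on $\alpha$. Its value at $\alpha=k$ is $e^{-\frac\pi2|k|^2}A(k)$, and the lemma follows on taking moduli.
\end{proof}

With $\alpha=0$, we obtain a first sum of squares:
\begin{equation}\label{sos}
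\av{|u|^4}=\int\gamma(k)\,|A(k)|^2\,dk .
\end{equation}
If $\Gamma=\Lambda$ is symplectic, then $|A|=A(0)$ on $\Gamma^\circ=\Lambda$, and \eqref{sos} reduces to \eqref{lattice}.

\subsection{The duality identity} Let $\F\varphi(k)=\int_{\C^d}\varphi(z)e^{2\pi i\omega(k,z)}dz$. On radial functions, $\F\varphi=\widehat\varphi$.

\begin{prop}\label{dual}
For every Schwartz function $\varphi$,
$$
\int\varphi\,|A|^2\,dk=\int\F\varphi\,|A|^2\,dk .
$$
\end{prop}

\begin{proof}
We compute $I=\av{|u\,R_\alpha u|^2}$ in two ways, using Parseval's identity and Lemma~\ref{coef}. First,
$$
I=\av{|\rho_\alpha|^2}=\int\gamma(k-\alpha)\,|A(k)|^2\,dk .
$$
Second,
$$
I=\av{\rho_0\,\rho_0(\cdot+\alpha)}=\int\gamma(k)e^{2\pi i\omega(k,\alpha)}\,|A(k)|^2\,dk .
$$
This is the claim for $\varphi=\gamma(\cdot-\alpha)$. Since $A$ is bounded, $T(\varphi)=\int(\varphi-\F\varphi)|A|^2dk$ is a tempered distribution, and we have shown that $T*\gamma=0$. Thus $\gamma\widehat T=0$, and $T=0$.
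\end{proof}

Combining Proposition \ref{dual} with \eqref{sos}, we get, for every certificate $H$,
\begin{equation}\label{master}
\av{|u|^4}=\int H(k)\,|A(k)|^2\,dk .
\end{equation}

\section{Lower bounds for the energy}\label{S3}

\subsection{Proof of Theorem \ref{thmLP}}
$(i)$ All the terms of the sum \eqref{master} are nonnegative, and the term $k=0$ equals $H(0)\av{|u|^2}^2$.

\medskip\noindent
$(ii)$ Choose $r>0$ such that $H\geq b$ on $\{|k|\leq r\}$. Let $\chi=|\widehat\phi|^2$, where $\phi$ is smooth, radial, supported in $\{|k|\leq r/2\}$, and normalized in $L^2$. Then $\chi$ is a probability density, $|\widehat\chi|\leq1$, and $\widehat\chi$ is supported in $\{|k|\leq r\}$. Hence $H\geq b\,|\widehat\chi|^2\gamma$. By \eqref{master} and Lemma \ref{coef},
$$
\int|u|^4\geq b\int|\widehat\chi|^2\,\gamma\,|A|^2\,dk=b\int\big(\chi*|u|^2\big)^2. \eqno\qed
$$

\subsection{Proof of Theorem \ref{thmsharp}}
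Let $g$ be given by \eqref{CKp}, and set $H=(\gamma-g)+\widehat g$. Then $H\geq0$ and $\widehat H=\gamma-\widehat g+g$, so $H$ is a certificate. Since $\Lambda^*=i\Lambda^\circ=i\Lambda$ and $\widehat g$ is radial, $H$ vanishes on $\Lambda\setminus\{0\}$. Applying \eqref{master} to $\theta_\Lambda$ gives $\beta(\theta_\Lambda)=H(0)$, while Theorem \ref{thmLP} gives $\beta_d\geq H(0)$. This proves the first assertion, and $(ii)$.

The lattice $E_8$ and the Leech lattice are unimodular, and each has an isometry whose square is $-1$ \cite{CS}. If this isometry is taken as multiplication by $i$, they become symplectic. They satisfy \eqref{CKp} by \cite{CKMRV}. Their theta series are $E_4$ and $E_4^3-720\Delta$, to be evaluated at $\tau=i$. There $E_6$ vanishes, so that $1728\Delta=E_4^3$. This gives $(i)$. \qed

\subsection{Proof of Theorem \ref{thmplane}}
Let $L_m$ be the Laguerre polynomials, with $L_m(0)=1$. On $\R^2$, the function $L_m(2\pi|k|^2)\gamma(k)$ is an eigenfunction of the Fourier transform, with eigenvalue $(-1)^m$. Therefore
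$$
H(k)=\Big(1+\sum_{m\ \mathrm{odd}}a_mL_m(2\pi|k|^2)\Big)\gamma(k)
$$
is a certificate whenever the sum is finite and the bracket is nonnegative. Lemma \ref{poly} provides such a polynomial, with value larger than $1.159590$ at the origin. We conclude by Theorem \ref{thmLP}. \qed

\begin{rem}
Most of the gap between $1$ and $\beta_\tr$ is already closed by the identity
$$
212+39L_1(t)-6L_3(t)=(t-7)^2(t+5),
$$
which yields $\beta_1\geq\frac{245}{212}>1.155$.
\end{rem}

\section{Classification of minimizers}\label{S4}

In this section $d=1$, $\Lambda=\Lambda_\tr$, and periodic states are normalized by $\av{|u|^2}=1$.

\begin{lem}\label{one}
Every $\Lambda$-periodic state is of the form $cR_\alpha\theta_\tr$.
\end{lem}

\begin{proof}
By \eqref{comm}, the quotient of the multipliers of $u$ and of $\theta_\tr$ is a character of $\Lambda$. It can be written $e^{2\pi i\omega(\alpha,\cdot)}$. Then $u/R_\alpha\theta_\tr$ is an elliptic function with at most one simple pole per cell, hence a constant.
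\end{proof}

\subsection{Proof of Theorem \ref{thmtori}}
The certificate of Lemma \ref{poly} does not vanish exactly on $\Lambda\setminus\{0\}$. We lower it slightly, so that it becomes negative at the six shortest vectors of $\Lambda$, and we show that the gain at these vectors exceeds the loss at all the others.

Let $P=p^2Q$ be as in Lemma \ref{poly}, and set
$$
\kappa=\frac{2\pi}{\sqrt3}=3.6275\dots,\qquad\sigma=\frac{16\pi}{29\sqrt3}=1.000716\dots,\qquad\delta=2.8\cdot10^{-4}.
$$
The certificate reads $H(k)=H_{n(k)}$, where $H_n=P(\sigma n)e^{-\kappa n}$. Here $\Gamma^\circ=\frac1m\Lambda$. Put $K=H-\delta\gamma$ and $D(k)=(1-|A(k)|^2)^{1/2}$. Applying \eqref{sos} and \eqref{master} to $u$ and to $\theta_\tr$, we get
\begin{equation}\label{diff}
(1-\delta)\big(\beta(u)-\beta_\tr\big)=\sum_{k\in\Gamma^\circ\setminus\Lambda}K(k)|A(k)|^2-\sum_{\lambda\in\Lambda\setminus\{0\}}K(\lambda)D(\lambda)^2 .
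\end{equation}

\medskip\noindent
\underline{Step 1: the first sum is nonnegative.} Let $k\in\Gamma^\circ\setminus\Lambda$. After rescaling, $mk$ is an Eisenstein integer of norm $m^2n(k)$. The primes $2$ and $5$ are inert and $3$ is ramified, so an Eisenstein integer whose norm is divisible by $m^2$ is divisible by $m$. Since $k\notin\Lambda$, we infer that $n(k)\in m^{-2}\Z\setminus\Z$. Thus $n(k)$ is at distance at least $1/81$ from $\Z$, and $y=\sigma n(k)$ satisfies
$$
|y-1|\geq0.0116,\qquad|y-3|\geq0.01,\qquad|y-4|\geq0.009,\qquad|y-7|\geq0.007 .
$$
The function $Q$ is increasing. The function $|p|$ is log-concave between consecutive zeros and monotone outside $[1,7]$. Evaluating them at the endpoints of the admissible intervals, we find
$$
\begin{array}{c|ccc}
 & 0\leq y\leq0.9 & 0.9\leq y\leq2.5 & y\geq2.5\\ \hline
|p(y)|\geq & 0.04 & 0.0049 & 0.0009\\
Q(y)\geq & 1 & 11.9 & 600
\end{array}
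$$
In each case $P(y)>\delta$, that is, $K(k)>0$.

\medskip\noindent
\underline{Step 2: reduction to the shortest vectors.} The number $D(k)$ is the distance, in operator norm, between the orthogonal projectors on $\C u$ and $\C R_ku$. Since the $R_k$ are unitary, \eqref{comm} gives $D(k+k')\leq D(k)+D(k')$.

Every $\lambda\in\Lambda\setminus\{0\}$ can be written uniquely as $av+bv'$, where $v$ is one of the six shortest vectors, $v'=e^{i\pi/3}v$, and $a\geq1$, $b\geq0$ are integers. Then $n(\lambda)=a^2+ab+b^2$ and
$$
D(\lambda)^2\leq(a+b)\big(aD(v)^2+bD(v')^2\big).
$$
Let $\eta=\sum_vD(v)^2$. Using Step 1 and $K\leq H$ in \eqref{diff}, we obtain
\begin{equation}\label{eta}
(1-\delta)\big(\beta(u)-\beta_\tr\big)\geq\Big[\big(\delta-P(\sigma)\big)e^{-\kappa}-S\Big]\eta,\qquad S=\sum_{(a,b)\neq(1,0)}(a+b)^2H_{a^2+ab+b^2}.
\end{equation}

\medskip\noindent
\underline{Step 3: estimate of $S$.} The series \eqref{lattice} gives
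$$
\beta_\tr=1+6e^{-\kappa}+6e^{-3\kappa}+6e^{-4\kappa}+12e^{-7\kappa}+\dots<1.15959527 .
$$
By \eqref{master} for $\theta_\tr$ and Lemma \ref{poly},
$$
\sum_{a\geq1,\,b\geq0}H_{a^2+ab+b^2}=\frac{\beta_\tr-P(0)}6<7.5\cdot10^{-7}.
$$
Hence the pairs with $a+b\leq3$ contribute at most $6.75\cdot10^{-6}$ to $S$.

The remaining pairs have $n=a^2+ab+b^2\geq\frac34(a+b)^2\geq12$, and at most $\sqrt n$ pairs give the same $n$. For $y\geq12$,
$$
\frac{P'(y)}{P(y)}\leq2\Big(\frac1{11}+\frac19+\frac18+\frac15\Big)+\frac8{12}<1.73 .
$$
Since $H_{12}<7\cdot10^{-9}$, it follows that $H_n\leq7\cdot10^{-9}e^{-1.8(n-12)}$ for $n\geq12$. These pairs therefore contribute at most
$$
7\cdot10^{-9}\sum_{n\geq12}\tfrac43n^{3/2}e^{-1.8(n-12)}<5\cdot10^{-7}.
$$
Altogether, $S<7.25\cdot10^{-6}$.

\medskip\noindent
\underline{Step 4: conclusion.} We have $P(\sigma)<2\cdot10^{-6}$ and $e^{-\kappa}>0.0265$, so $(\delta-P(\sigma))e^{-\kappa}>7.36\cdot10^{-6}$. By \eqref{eta},
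$$
\beta(u)-\beta_\tr\geq10^{-7}\eta\geq0 .
$$
If $\beta(u)=\beta_\tr$, then $\eta=0$. Thus $u$ is an eigenfunction of each $R_v$, so it is $\Lambda$-periodic, and Lemma~\ref{one} applies. The converse is clear. \qed

\subsection{Proof of Theorem \ref{thmrigid}}
Let $u$ be $\Gamma$-periodic, and extend $A$ by zero outside $\Gamma^\circ$. By Lemma \ref{coef}, the hypothesis means that $A(k)=0$ unless $n(k)\in\Z$.

\medskip\noindent
\underline{Step 1: the mass of each circle.} For $\mathfrak{Im}\,\tau>0$, set
$$
\Theta(\tau)=\sum_{k\in\Gamma^\circ}|A(k)|^2e^{2\pi i\tau n(k)}-\sum_{\lambda\in\Lambda}e^{2\pi i\tau n(\lambda)}.
$$
This function is $1$-periodic and vanishes at $i\infty$. Applied to $e^{-\pi s|k|^2}$ with $s=-i\sqrt3\,\tau$, Proposition~\ref{dual} gives
$$
\Theta\big(-1/(3\tau)\big)=-i\sqrt3\,\tau\,\Theta(\tau).
$$
Hence the form $\Theta^2d\tau$ changes sign under $\tau\mapsto-1/(3\tau)$. It is therefore invariant under $\tau\mapsto\tau+1$ and $\tau\mapsto\tau/(3\tau+1)$, which generate $\Gamma_0(3)/\{\pm1\}$. The two cusps of this group are exchanged by $\tau\mapsto-1/(3\tau)$, so $\Theta^2$ is a cusp form of weight two. Since $X_0(3)$ has genus zero, $\Theta=0$. In particular,
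$$
\sum_{n(k)=1}|A(k)|^2=6,\qquad A(k)=0\ \mbox{ if }\ n(k)=2 .
$$

\medskip\noindent
\underline{Step 2: the first circle carries a hexagon.} Let $w=\sum_{n(k)=1}\ov{A(k)}R_ku$, so that $\av{w\ov u}=6$. If $n(k)=n(k')=1$ and $k,k'$ make an angle $\vartheta$, then $n(k-k')=2-2\cos\vartheta$. By Step 1, $A(k-k')=0$ unless $\vartheta\in\frac\pi3\Z$, a relation which we denote by $k\sim k'$. By the Cauchy--Schwarz inequality,
\begin{align*}
36\leq\av{|w|^2}&\leq\sum_{k\sim k'}|A(k)||A(k')||A(k-k')|\\
&\leq\sum_{k\sim k'}|A(k)||A(k')|\leq6\sum_{n(k)=1}|A(k)|^2=36 .
\end{align*}
Equality holds throughout. The last inequality shows that $|A|$ is constant on each class of $\sim$, and these classes are regular hexagons. Choose one on which $|A|\neq0$. The previous inequality shows that $|A(k-k')|=1$ for adjacent vertices $k,k'$. These differences generate a rotated copy of $\Lambda$, with respect to which $u$ is therefore periodic. Lemma \ref{one} completes the proof. \qed

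\section{The energy of a fast rotating condensate}\label{S5}

We prove Theorem \ref{thmBEC}. Let $\epsilon=\sqrt{\pi h}$. The admissible functions are $v(w)=\epsilon^{-1}u(w/\epsilon)$, where $u\in\E$ has unit mass.

\medskip\noindent
\underline{Step 1: lower bound.} Let $H$ be a certificate, and take $b$ and $\chi$ as in Theorem~\ref{thmLP}~$(ii)$. The probability density $\rho=\epsilon^{-2}\chi(\cdot/\epsilon)*|v|^2$ satisfies
$$
\int|v|^4\geq b\int\rho^2,\qquad\int|w|^2\rho=\int|w|^2|v|^2+\epsilon^2\int|z|^2\chi .
$$
For $\nu=\sqrt{2bG/\pi}$, integrate the pointwise inequality
$$
|w|^2\rho+\frac{bG}2\rho^2\geq\nu\rho-\frac{(\nu-|w|^2)_+^2}{2bG}.
$$
This gives $e_h\geq\frac23\nu-\epsilon^2\int|z|^2\chi$. Letting $h\to0$ and then $b\to H(0)$, we obtain
$$
\liminf_{h\to0}e_h\geq\frac23\sqrt{\frac{2H(0)G}\pi}.
$$
By Section \ref{S3}, we may take $H(0)>1.15959$, and $H(0)=\beta_\tr$ under \eqref{CKp}.

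\medskip\noindent
\underline{Step 2: upper bound.} We recall the construction of \cite{ABN}. Normalize $\theta_\tr$ by $\av{|\theta_\tr|^2}=1$, and let $a\in C_c^\infty(\C)$ be real with $\int a^2=1$. The orthogonal projector $\Pi$ on $\E$ has a kernel of modulus $e^{-\frac\pi2|z-z'|^2}$, and this kernel reproduces bounded states. Hence $u=\Pi\big(\epsilon\,a(\epsilon\,\cdot)\theta_\tr\big)$ corresponds to
$$
v(w)=a(w)\,\theta_\tr(w/\epsilon)+O\big(\epsilon(1+|w|)^{-3}\big).
$$
As $\epsilon\to0$, its mass tends to $1$ and its energy tends to $\int|w|^2a^2+\frac12\beta_\tr Ga^4$. It remains to let $a^2$ approach $(\nu-|w|^2)_+/(\beta_\tr G)$, where $\nu=\sqrt{2\beta_\tr G/\pi}$. \qed

\appendix

\section{An explicit polynomial}

As in \cite{CE}, we force double zeros near the first radii of the lattice. In the variable $t=2\pi|k|^2$, these radii are $\frac{4\pi}{\sqrt3}j$ for $j=1,3,4,7$. We replace $\frac{4\pi}{\sqrt3}=7.255\dots$ by $\frac{29}4$, so that the following lemma is a finite statement about rational numbers.

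\begin{lem}\label{poly}
There is a unique polynomial
$$
P(y)=1+\sum_{m=1,3,\dots,15}a_mL_m\Big(\frac{29}4y\Big)
$$
with double zeros at $y=1,3,4,7$. Write
$$
P=p^2Q,\qquad p(y)=(1-y)\Big(1-\frac y3\Big)\Big(1-\frac y4\Big)\Big(1-\frac y7\Big).
$$
Then $1.15959078<P(0)<1.15959081$ and, up to $10^{-4}$ in each coefficient,
\begin{align*}
Q(y)={}&1.1596+3.0872\,y+3.9210\,y^2+3.9118\,y^3\\
&+1.2931\,y^4+2.0893\,y^5-0.7397\,y^6+0.7151\,y^7 .
\end{align*}
On $[0,\infty)$, we have $Q>0$, $Q'>0$ and $yQ'<8Q$. In particular, $P\geq0$ there.
\end{lem}

\begin{proof}
The conditions $P(j)=P'(j)=0$ form a linear system of eight equations in eight unknowns. Its entries are obtained at $t=\frac{29}4,\frac{87}4,29,\frac{203}4$ from
$$
(m+1)L_{m+1}=(2m+1-t)L_m-mL_{m-1},\qquad tL_m'=m(L_m-L_{m-1}).
$$
Order the equations by increasing $t$. At the first node, take the condition on $t\frac{d}{dt}$ before the condition on the value, and do the opposite at the other nodes. Gaussian elimination of $a_1,a_3,\dots,a_{15}$ then has nonzero pivots, of approximate moduli
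$$
7.25,\quad41.7,\quad9.93\cdot10^3,\quad9.22\cdot10^4,\quad5.16\cdot10^5,\quad2.25\cdot10^6,\quad2.80\cdot10^{10},\quad2.81\cdot10^{11}.
$$
Rounded to nine decimals, the solution is
$$
\begin{array}{lrclr}
a_1=&0.177933533&\qquad&a_9=&0.000071603\\
a_3=&-0.020730988&&a_{11}=&-0.000101515\\
a_5=&0.002978314&&a_{13}=&0.000043521\\
a_7=&-0.000587183&&a_{15}=&-0.000016490
\end{array}
$$
and $P(0)=1+\sum a_m$. The coefficients of $Q$ are obtained from the unrounded solution by expanding $L_m(t)=\sum_j\binom mj(-t)^j/j!$ and dividing by $p^2$.

Write $Q=\sum q_jy^j$. Only $q_6$ is negative, and $q_6^2<q_5q_7$. Hence the three trinomials
$$
q_5+q_6y+q_7y^2,\qquad5q_5+6q_6y+7q_7y^2,\qquad3q_5+2q_6y+q_7y^2
$$
have negative discriminant. This gives the positivity of $Q$, $Q'$ and $8Q-yQ'$.
\end{proof}

\begin{rem}
Identity \eqref{master} for $\theta_\tr$ provides a check on these figures. The table gives $\beta_\tr-P(0)\approx4.47\cdot10^{-6}$. Summing $H$ over $\Lambda_\tr\setminus\{0\}$ by means of the factored form gives $4.18\cdot10^{-6}$ from $n=9$, $0.23\cdot10^{-6}$ from $n=1$, and $0.06\cdot10^{-6}$ from all the other circles.
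\end{rem}

\begin{thebibliography}{99}

\bibitem{Ab} A. A. Abrikosov, On the magnetic properties of superconductors of the second group. \emph{Soviet Phys. JETP} 5 (1957).

\bibitem{ABN} A. Aftalion, X. Blanc and F. Nier, Lowest Landau level functional and Bargmann spaces for Bose--Einstein condensates. \emph{J. Funct. Anal.} 241 (2006).

\bibitem{AS} A. Aftalion and S. Serfaty, Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$. \emph{Selecta Math.} 13 (2007).

\bibitem{CE} H. Cohn and N. Elkies, New upper bounds on sphere packings I. \emph{Ann. of Math.} 157 (2003).

\bibitem{CK} H. Cohn and A. Kumar, Universally optimal distribution of points on spheres. \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas. \emph{Ann. of Math.} 196 (2022).

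\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}. Springer, 1999.

\bibitem{FK} S. Fournais and A. Kachmar, Nucleation of bulk superconductivity close to critical magnetic field. \emph{Adv. Math.} 226 (2011).

\bibitem{GGT} P. G\'erard, P. Germain and L. Thomann, On the cubic lowest Landau level equation. \emph{Arch. Ration. Mech. Anal.} 231 (2019).

\bibitem{GST} P. Germain, V. Schwinte and L. Thomann, On the stability of the Abrikosov lattice in the lowest Landau level. Preprint, 2024.

\bibitem{Ha} F. D. M. Haldane, Self-duality and long-wavelength behavior of the Landau-level guiding-center structure function, and the shear modulus of fractional quantum Hall fluids. Preprint, 2011.

\bibitem{He} H. Hedenmalm, Bloch functions, asymptotic variance, and geometric zero packing. \emph{Amer. J. Math.} 142 (2020).

\bibitem{KRA} W. H. Kleiner, L. M. Roth and S. H. Autler, Bulk solution of Ginzburg--Landau equations for type II superconductors: upper critical field region. \emph{Phys. Rev.} 133 (1964).

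\bibitem{KMP} P. Kravchuk, D. Maz\'a\v c and S. Pal, Automorphic spectra and the conformal bootstrap. \emph{Comm. Amer. Math. Soc.} 4 (2024).

\bibitem{Mo} H. L. Montgomery, Minimal theta functions. \emph{Glasgow Math. J.} 30 (1988).

\bibitem{Mu} D. Mumford, \emph{Abelian varieties}. Oxford University Press, 1970.

\bibitem{NR} D.-T. Nguyen and N. Rougerie, Thomas--Fermi profile of a fast rotating Bose--Einstein condensate. \emph{Pure Appl. Anal.} 4 (2022).

\bibitem{NV} S. Nonnenmacher and A. Voros, Chaotic eigenfunctions in phase space. \emph{J. Stat. Phys.} 92 (1998).

\bibitem{OAI} OpenAI, preprint on the universal optimality of the triangular lattice, 2026. Quoted from memory and not used in any proof.

\bibitem{PS} M. Petrache and S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture. \emph{Proc. Amer. Math. Soc.} 148 (2020).

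\bibitem{Si} W. M. Siebert, Studies of Woodward's uncertainty function. \emph{Quart. Progress Report, Research Laboratory of Electronics, MIT} (1958).

\end{thebibliography}

\end{document}
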